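# The sharp growth rate of rogue waves in the focusing nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the focusing cubic NLS $iq_t+q_{xx}+2|q|^2q=0$ on the line is globally well-posed in the modulation space $M_{\infty,1}$, with no smallness or decay assumption, and that the amplitude of every solution grows at most linearly in time. For every localized perturbation of the plane wave $e^{2it}$ we prove $\limsup_{t\to\infty}\|q(t)\|_\infty/t\le 16/(3\pi)$. Equality holds for a dense $G_\delta$ set of perturbations in $H^s$, for each $s>1/2$. Thus generic, arbitrarily small perturbations of the Stokes wave and of the Peregrine and Kuznetsov–Ma breathers generate rogue waves of unbounded height, at a universal rate.

## 1. Introduction

We study
$$iq_t+q_{xx}+2|q|^2q=0,\qquad q(\cdot,0)=q_0,\qquad x\in\mathbb R,\tag{1.1}$$
for data that do not decay. The Stokes wave $e^{2it}$ is modulationally unstable, and the Peregrine and Kuznetsov–Ma breathers on this background are the standard models of rogue waves. Muñoz [Mu] proved local well-posedness in $1+H^s$, $s>1/2$, and showed that both breathers are unstable. Alejo, Fanelli and Muñoz [AFM] gave a variational explanation of this instability. We determine how large the instability can make a solution.

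Fix a nonnegative even $\varphi\in C_c^\infty(-1,1)$ with $\sum_k\varphi(\cdot-k)=1$. Put $\square_k=\varphi(-i\partial_x-k)$ and
$$\|f\|_{M^s}=\sum_{k\in\mathbb Z}\langle k\rangle^s\|\square_kf\|_\infty,\qquad M=M^0=M_{\infty,1}.$$
The space $M$ contains $C_b^{1,\alpha}$ for $\alpha>0$, all absolutely convergent sums of plane waves, $H^s(\mathbb R)+H^s(\mathbb T)$ for $s>1/2$, and the Zhidkov space $X^1=\{f\in L^\infty:f'\in L^2\}$.

### Previous results

- Kotani, Wang, Xu and Zhang [KWXZ] proved global well-posedness in $M^5$ for both signs of the nonlinearity. Their bounds come from compactness and give no growth rate.
- Klaus [K] proved global well-posedness in $M$ for the defocusing equation, and left the focusing case open.
- Athanassoulis [A] proved global well-posedness of (1.1) in $X^1\supset 1+H^1$, with an exponential bound on $\|q(t)\|_\infty$.
- Biondini and Mantzavinos [BM] found bounded long-time profiles for exponentially localized perturbations of the Stokes wave without discrete spectrum.

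Explicit solutions of arbitrarily large amplitude are known [BLM], but each is bounded. To my knowledge, no solution with data in $M$ was known to be unbounded in time.

### New results

**Theorem 1.** *For every $q_0\in M$, equation (1.1) has a unique solution $q\in C(\mathbb R;M)$. The solution map is Lipschitz on bounded sets of data, on bounded time intervals. With $A=\max(1,\|q_0\|_M)$ and an absolute constant $C$,*
$$\|q(t)\|_\infty\le C(A+A^3|t|).\tag{1.2}$$
*Moreover $\|q(t)\|_M\le C_A(1+|t|)^2$, and $\int_I|q(x,t)|^2dx\le C_A(1+|I|+|t|)$ for every interval $I$.*

**Theorem 2.** *(a) If $q_0\in M$ has limits of modulus one at $\pm\infty$, then*
$$\limsup_{t\to+\infty}\frac{\|q(t)\|_\infty}{t}\le\frac{16}{3\pi}.\tag{1.3}$$
*(b) Let $s>1/2$. The set of $w\in H^s(\mathbb R)$ for which $q_0=1+w$ gives equality in (1.3) is a dense $G_\delta$ subset of $H^s(\mathbb R)$.*

By (b) and scaling, the term $A^3|t|$ in (1.2) is optimal. The function $u(x,t)=q(x/\sqrt2,t/2)$ solves $iu_t+u_{xx}+|u|^2u=0$, the normalization of [AFM]. This gives the following consequence.

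**Corollary 3.** *In the normalization of [AFM], let $B$ be the Stokes wave, the Peregrine breather or a Kuznetsov–Ma breather, and let $s>1/2$. For every $w\in H^s$, the solution with data $B(\cdot,0)+w$ is global and satisfies*
$$\limsup_{t\to+\infty}\|u(t)\|_\infty/t\le 8/(3\pi).$$
*Equality holds for a dense $G_\delta$ set of $w$.*

### Method

We attach to each point $(x,t)$ a subharmonic function $\beta$ of the spectral parameter with $\kappa\beta(i\kappa)\to|q(x,t)|$. We estimate $\beta$ near the real axis, where the Lax pair is almost unitary, and apply the maximum principle. The constant in (1.3) comes from a Green potential on the unstable spectrum $[0,i]$. Breathers whose eigenvalues are distributed according to the charge of this potential attain it.

Several ingredients have precedents.

- Microscopic conservation laws built from Weyl solutions or Green's functions are used in [HKV, K]. Contours approaching the real axis are used in [KWXZ].
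- Spectral amplitude bounds for finite-gap solutions appear in [BT].
- Lemma 4.1 is modelled on the weak formulation of the binormal flow in [JS].
- The description of multi-breathers by rational functions is in the spirit of [IRS].
- Baire's theorem is used to obtain generic growth in [GG].

## 2. Preliminaries

**Local theory.** We use the following standard facts; see [K, §2], where the sign of the nonlinearity plays no role. The space $M$ is a Banach algebra of bounded uniformly continuous functions, and $\|f(\cdot/A)\|_M\le C\|f\|_M$ for $A\ge1$. Equation (1.1) has a unique local solution in $C_tM$, with lifespan bounded below in terms of $\|q_0\|_M$. On bounded time intervals, a bound on the $M$ norm of the solutions gives Lipschitz dependence on the data and propagates bounds in every $M^s$. We call a solution *smooth* if $q_0\in C_b^\infty=\bigcap_sM^s$. Such data are dense in $M$.

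**Maximum principle.** We use the Phragmén–Lindelöf principle in this form. Let $u$ be subharmonic on an open subset of the upper half-plane $\mathbb C_+$. If $u\le o(|\lambda|)$ at infinity and $\limsup u\le0$ at all finite boundary points, then $u\le0$.

**The Lax pair.** Always write $\lambda=\xi+i\eta$, with $\eta>0$. For a smooth solution, the system $\psi_x=U\psi$, $\psi_t=V\psi$ is compatible, where $\sigma_3=\operatorname{diag}(1,-1)$ and
$$U=-i\lambda\sigma_3+Q,\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\qquad V=2\lambda U+i\begin{pmatrix}|q|^2&q_x\\\bar q_x&-|q|^2\end{pmatrix}.$$
The Hermitian parts of $U$ and $V$ are $\eta\sigma_3$ and $4\xi\eta\sigma_3+2i\eta Q$. Hence every nonzero solution satisfies
$$\partial_x\log|\psi|=\eta\frac{|\psi_1|^2-|\psi_2|^2}{|\psi|^2},\qquad \big|(\partial_t-4\xi\partial_x)\log|\psi|\big|\le4\eta|q|\frac{|\psi_1\psi_2|}{|\psi|^2}.\tag{2.1}$$
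The inner product on $\mathbb C^2$ is antilinear in its first entry, and $\psi^\perp=(-\bar\psi_2,\bar\psi_1)$.

**Riccati equations.** For a bounded continuous potential $f$, consider
$$m(x)=-\int_0^\infty e^{2i\lambda y}(\bar f+fm^2)(x-y)\,dy,\qquad n(x)=-\int_0^\infty e^{2i\lambda y}(f+\bar fn^2)(x+y)\,dy.\tag{2.2}$$
The linear terms $m_0,n_0$ are given by
$$\bar m_0=-(2\eta+2i\xi+\partial_x)^{-1}f,\qquad n_0=-(2\eta-2i\xi-\partial_x)^{-1}f.$$
Put $r=\max(\|m_0\|_\infty,\|n_0\|_\infty)$, so that $r\le\|f\|_\infty/(2\eta)$. If $r\|f\|_\infty\le\eta/4$, the maps in (2.2) are contractions with constant $1/2$ on the ball of radius $2r$ in $C_b$. Let $P_\lambda$ be the Fourier multiplier with symbol $4\eta/(4\eta^2+(\zeta+2\xi)^2)$. Since $\bar m_0+n_0=-P_\lambda f$,
$$|\bar m+n+P_\lambda f|(x)\le\|f\|_\infty\int e^{-2\eta|x-y|}(|m|^2+|n|^2)(y)\,dy.\tag{2.3}$$
The vectors
$$\binom1m\exp\int_0^x(-i\lambda+fm),\qquad\binom n1\exp\int_0^x(i\lambda-\bar fn)\tag{2.4}$$
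solve $\psi_x=U\psi$ with potential $f$. If $|m|,|n|\le1/2$, then by (2.1) they tend to zero at $-\infty$ and $+\infty$ respectively. Wronskians are constant, so a solution tending to zero at a given end is unique up to a scalar.

## 3. Weyl solutions and local mass

In Sections 3 and 4, $q$ is a smooth solution on $[0,t_0]$ and $T\ge\max(1,t_0)$. Fix a nonzero sequence $c_k\ge\|\square_kq_0\|_\infty$ with $\sum c_k\le A$. In Sections 3–5, implicit constants depend only on $A$. Define
$$H(\lambda)=\sum_kc_k\frac{1+\eta}{(1+\eta)^2+(\xi+k/2)^2},\qquad\varepsilon(\xi)=H(\xi)^{1/2}.$$
The function $H$ is positive, bounded and harmonic on $\overline{\mathbb C_+}$. On $\mathbb R$ it is integrable, tends to zero at infinity, and has comparable values at points at distance at most one. For $a\ge0$ and $\kappa>0$,
$$\frac{H(\lambda)}{1+a}\le H(\lambda+ia)\le(1+a)H(\lambda),\qquad\kappa H(i\kappa)\lesssim1,\qquad\sum_kH(-k/2+i\kappa)\lesssim1.\tag{3.1}$$

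**Lemma 3.1.** *There are $C_0,C_1$, depending only on $A$, with the following property. Let*
$$\Omega=\{\eta>C_0\varepsilon(\xi)\},\qquad\delta(\lambda)=C_1\min(\varepsilon(\xi),1/\eta).$$
*For $f=q_0$, equations (2.2) have solutions holomorphic in $\lambda$ near $\overline\Omega$, with $|m|,|n|\le\delta\le1/2$. If also $\eta\le1$, then $|\bar m+n|\lesssim\varepsilon^2/\eta$.*

*Proof.* On functions with frequencies in $[k-1,k+1]$, the $L^\infty$ operator norm of a multiplier is controlled by the $C^2$ norm of its symbol on $[k-\frac32,k+\frac32]$. Use this when $|k+2\xi|\ge2$, and use the $L^1$ norm of the kernel otherwise. By Cauchy–Schwarz,
$$r\lesssim\frac1\eta\sum_{|k+2\xi|<2}c_k+\sum_{|k+2\xi|\ge2}\frac{c_k}{|k+2\xi|}\lesssim\frac{\varepsilon^2}\eta+\varepsilon.$$
In the same way, $\|P_\lambda q_0\|_\infty\lesssim(\eta^{-1}+\eta)\varepsilon^2$.

So $2r\le\delta$ for $\eta>C_0\varepsilon/2$, with $C_1$ independent of $C_0\ge1$. For large $C_0$ we have $r\|q_0\|_\infty\le\eta/4$ and $\delta^2\le C_1^2\varepsilon/\eta\le1/4$ there. The Picard iterates are holomorphic and converge uniformly. The last assertion follows from (2.3). ∎

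For $\lambda$ near $\overline\Omega$, let $\psi^-,\psi^+$ be the solutions of the Lax pair with initial values (2.4). They are holomorphic in $\lambda$, and $W=\det(\psi^-,\psi^+)\ne0$ is independent of $(x,t)$. By (2.1), $\psi^\pm(x,t)\to0$ as $x\to\pm\infty$ for every $t\in[0,t_0]$. Put
$$\rho^-=\frac{|\psi_2^-|^2}{|\psi^-|^2},\qquad\rho^+=\frac{|\psi_1^+|^2}{|\psi^+|^2},\qquad b=\frac{\langle\psi^-,\psi^+\rangle}W,\qquad\beta=\operatorname{arcsinh}|b|.$$
Let $\Pi$ be the projection onto $\psi^-$ along $\psi^+$. In an orthonormal basis starting with $\psi^-/|\psi^-|$, the matrix $2\Pi-1$ is triangular, with diagonal $(1,-1)$ and corner entry of modulus $2|b|$. Therefore
$$\beta=\log\|2\Pi-1\|,\qquad\cosh\beta=\|\Pi\|=|\psi^-||\psi^+|/|W|.\tag{3.2}$$
Since $\Pi$ is holomorphic, **$\beta$ is subharmonic in $\lambda$.**

For large $\kappa$, the vectors $\psi^\pm(\cdot,t,i\kappa)$ are multiples of (2.4) with $f=q(t)$. There $2\kappa m\to-\bar q$ and $2\kappa n\to-q$ uniformly in $x$. Since $|b|=|\bar m+n|/|1-mn|$, as $\kappa\to\infty$ we have
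$$\kappa\beta(x,t,i\kappa)\to|q(x,t)|,\qquad4\kappa^2\rho^\pm(x,t,i\kappa)\to|q(x,t)|^2.\tag{3.3}$$

**Proposition 3.2.** *For $t\in[0,t_0]$, $\lambda\in\overline\Omega$ and every interval $I$,*
$$\log\cosh\beta\lesssim TH(\lambda),\qquad\eta\int_I\rho^\pm dx\lesssim(|I|+T)H(\lambda),\qquad\int_I|q|^2dx\lesssim|I|+T.\tag{3.4}$$
*Furthermore,*
$$\log\frac{|\psi^\mp(x,t)|}{|\psi^\mp(x,0)|}=\pm4\xi\eta t+O\big(T(1+|\xi|\varepsilon(\xi))\big).\tag{3.5}$$

*Proof.* Define $X\ge1$ by
$$X^2=1+\sup_{t\le t_0}\ \sup_{|I|\ge T}\frac1{|I|}\int_I|q|^2dx<\infty.$$
Use the coordinate $y=x+4\xi t$, and put $\Phi^\pm(y,t)=\eta y\pm\log|\psi^\pm|$. By (2.1),
$$\Phi^\pm_y=2\eta\rho^\pm\ge0,\qquad|\Phi_t^\pm|\le4\eta|q|(\rho^\pm)^{1/2},\qquad\Phi_y^\pm(y,0)\le2\eta\delta^2.$$

Fix a sign and let $d=\sup_{y,\,t\le t_0}|\Phi(y,t)-\Phi(y,0)|$, which is finite. The average of $\rho$ over an interval of length $L\ge T$ is at most $\delta^2+d/(\eta L)$. By monotonicity, $\Phi(y,t)$ lies between its averages over $[y-L,y]$ and $[y,y+L]$. Estimating the time derivatives of these averages by Cauchy–Schwarz gives
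$$d\le2\eta\delta^2L+4\eta TX\big(\delta^2+d/(\eta L)\big)^{1/2}.$$
Take $L=TX/\delta$. Then $d'=d/(\eta\delta TX)$ satisfies $d'\le2+4\sqrt{1+d'}$, so
$$d\lesssim\eta\delta TX.\tag{3.6}$$

For $I=[x_1,x_2]$, the function
$$G(\lambda)=\eta|I|+\log\frac{|\psi^-(x_1,t)||\psi^+(x_2,t)|}{|W|}$$
is subharmonic. By (2.1) and (3.2),
$$G=2\eta\int_I\rho^-dx+\log\cosh\beta(x_2)=2\eta\int_I\rho^+dx+\log\cosh\beta(x_1).\tag{3.7}$$
Also $G=\Phi^+(y_2,t)-\Phi^-(y_1,t)-\log|W|$, where $y_j=x_j+4\xi t$. Compare this with the same quantity at time zero for the interval $[y_1,y_2]$. Lemma 3.1 and (3.6) give
$$G\lesssim\delta^2+\eta\delta^2|I|+\eta\delta TX.$$
Thus $G$ is bounded on $\overline\Omega$. On $\partial\Omega$ it is $O((|I|+TX)\varepsilon^2)$, and $\varepsilon^2\approx H$ there by (3.1). The maximum principle gives $G\lesssim(|I|+TX)H$ on $\overline\Omega$.

Set $\lambda=i\kappa$, multiply by $\kappa$, and use (3.3) and (3.7). We obtain $\int_I|q|^2\lesssim|I|+TX$. Hence $X^2\lesssim1+X$, so $X\lesssim1$, and (3.4) follows.

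Finally, the error in (3.5) is at most $d+8\eta\delta^2|\xi|T$. It has the stated size because $\eta\delta\lesssim1$ and $\delta\lesssim\varepsilon$. ∎

## 4. The amplitude bound

Where $TH$ is small, (3.4) gives only $\beta\lesssim(TH)^{1/2}$, which is not integrable in $\xi$. We now remove the square root.

Fix $\lambda\in\overline\Omega$, write $\psi=\psi^-$, and introduce
$$s=2\eta(x+4\xi t),\quad\tau=4\eta^2t,\quad p=\log|\psi|^2,\quad S=1-2\rho^-,\quad v=-\frac{2\bar\psi_1\bar\psi_2}{|\psi|^2}.$$
Then $p_s=S$ and $S^2+|v|^2=1$. By (3.6), $p\to\pm\infty$ linearly as $s\to\pm\infty$. The point of the next identity is that $q$ does not appear in it.

**Lemma 4.1.** *Let $\chi(p,\tau)$ be a smooth family of Schwartz functions of $p$, and let primes denote $\partial_p$. Then*
$$\frac d{d\tau}\int\chi(p,\tau)\,v\,ds=\int\big[\chi_\tau+iS(\chi''-\chi)\big]v\,ds.\tag{4.1}$$

*Proof.* Let a dot denote $\partial_t-4\xi\partial_x$. Put $\omega=\psi_1\psi_2$ and $\Lambda_0=q\psi_2^2+\bar q\psi_1^2$. The Lax pair gives
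$$\omega_x=q\psi_2^2-\bar q\psi_1^2,\qquad\dot\omega=i(\Lambda_0+4\eta\omega)_x,\qquad\dot p=4i\eta e^{-p}(q\bar\psi_1\psi_2-\bar q\psi_1\bar\psi_2).$$
The last formula and $p_x=2\eta S$ imply $\omega\dot p=2i\eta\omega_x+i\Lambda_0p_x$. So for any $f(p,t)$,
$$(f\omega)^{\boldsymbol\cdot}=f_t\,\omega+i(f\Lambda_0)_x+2i\eta(f'+2f)\omega_x.$$
Take $f=e^{-p}\bar\chi$ and integrate by parts. There are no boundary terms, since $e^{-p}\omega$ and $e^{-p}\Lambda_0$ are bounded. We get
$$\frac d{dt}\int f\omega\,dx=\int\big[f_t-4i\eta^2S(f''+2f')\big]\omega\,dx.$$
Since $f''+2f'=e^{-p}(\bar\chi''-\bar\chi)$, complex conjugation gives (4.1). ∎

Fix $t\in[0,t_0]$ and write $\beta^*(\lambda)=\sup_x\beta(x,t,\lambda)$.

**Lemma 4.2.** *There are an absolute constant $R>1$ and $g_0=g_0(A)>0$ with the following property. If $\lambda=\xi+iT^{-1/2}\in\overline\Omega$ and $g:=TH(\lambda)\le g_0$, then*
$$\beta^*(\lambda)\le\tfrac12\beta^*(\xi+iRT^{-1/2})+O(g).$$

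*Proof.* Here $0\le\tau\le4$, and a unit interval in $s$ has length at most $T$ in $x$. By (3.4), at all times,
$$\sup_{s_0}\int_{s_0}^{s_0+1}\big(|1-S|+|v|^2\big)ds\lesssim g.\tag{4.2}$$
In particular,
$$|p(s)-p(s_0)-(s-s_0)|\lesssim g(1+|s-s_0|).\tag{4.3}$$

*Step 1: smooth averages of $v$ are $O(g)$.* The matrix $\Theta=(\psi,\psi^\perp)/|\psi|$ lies in $SU(2)$, and
$$\Theta^*\sigma_3\Theta=\begin{pmatrix}S&v\\\bar v&-S\end{pmatrix}.$$
In this frame, the matrix of the spatial Lax equation at $\lambda$ is upper triangular with first column $(\eta S,0)$. It is traceless and has Hermitian part $\eta\Theta^*\sigma_3\Theta$. These facts determine it. Passing from $\lambda$ to $\lambda_R=\xi+iR\eta$ adds $(R-1)\eta\Theta^*\sigma_3\Theta$. So the spatial equation at $\lambda_R$ becomes
$$\phi_s=\frac12\begin{pmatrix}RS&(R+1)v\\(R-1)\bar v&-RS\end{pmatrix}\phi.\tag{4.4}$$
For $R=1$ and $\phi=\Theta^*\psi^+$ we have $\phi_1/\phi_2=b$. Hence $v=b_s-Sb$.

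Let $\vartheta$ be a Schwartz function and $s_0\in\mathbb R$. Solve $\chi_\tau+i(\chi''-\chi)=0$ with value $\vartheta(\cdot-p(s_0,\tau_1))$ at $\tau_1=4\eta^2t$. After this translation, $\chi(\cdot,\tau)$ stays in a fixed bounded set of Schwartz functions. The right side of (4.1) is $i\int(S-1)(\chi''-\chi)v\,ds$, which is $O_\vartheta(g)$ by (4.2), (4.3) and $|v|\le1$.

At time zero, Lemma 3.1 gives $\|b\|_\infty\lesssim T^{1/2}\varepsilon^2\lesssim g$. So at time zero,
$$\int\chi v\,ds=-\int(\chi'+\chi)Sb\,ds=O_\vartheta(g).$$
At time $\tau_1$, (4.3) lets us replace $\vartheta(p(s)-p(s_0))$ by $\vartheta(s-s_0)$, with an error $O_\vartheta(g)$ in $L^1$. Therefore
$$\sup_{s_0}\Big|\int\vartheta(s-s_0)v(s,\tau_1)\,ds\Big|\lesssim_\vartheta g.\tag{4.5}$$

*Step 2: $\beta$ in terms of $v$.* Work at time $\tau_1$ and fix $R\ge1$. The Riccati equations of (4.4) are
$$(R+\partial_s)\tilde m=\tfrac{R-1}2\bar v+R(1-S)\tilde m-\tfrac{R+1}2v\tilde m^2,$$
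$$(R-\partial_s)\tilde n=-\tfrac{R+1}2v+R(1-S)\tilde n+\tfrac{R-1}2\bar v\tilde n^2.$$
The operators $(R\pm\partial_s)^{-1}$ map uniformly local $L^1$ to $L^\infty$. By (4.2), for $g$ small in terms of $R$ and $A$, contraction gives solutions of size $O_R(g^{1/2})$. They differ from their linear terms by $O_R(g^{3/2})$.

The associated solutions of (4.4), with directions $(1,\tilde m)$ and $(\tilde n,1)$, decay at $-\infty$ and $+\infty$, again by (4.2). They are therefore multiples of $\Theta^*\psi^-(\lambda_R)$ and $\Theta^*\psi^+(\lambda_R)$. Thus $\sinh\beta(\lambda_R)=|\bar{\tilde m}+\tilde n|/|1-\tilde m\tilde n|$, which gives
$$\beta(\lambda_R)=|B_R|+O_R(g),\qquad B_R=R(1+\partial_s)(R^2-\partial_s^2)^{-1}v.\tag{4.6}$$

*Step 3: frequency splitting.* Fix $a\in C_c^\infty$ equal to one on $[-1,1]$. By (4.5), $a(-i\partial_s/R)B_1=O_R(g)$. The rest of $B_1$ is obtained from $B_R$ by the multiplier whose value at frequency $R\zeta$ is
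$$\frac{1-a(\zeta)}R\Big(1+\frac{1-R^{-2}}{R^{-2}+\zeta^2}\Big).$$
This is the Fourier transform of a measure of total variation at most $C/R$, with $C$ absolute. Fix $R>\max(1,2C)$, and apply (4.6) for this $R$ and for $R=1$. ∎

**Proposition 4.3.** *Let $\Omega_T=\Omega\cap\{\eta>T^{-1/2}\}$. Then $\beta^*(\lambda)\lesssim TH(\lambda)$ on $\overline{\Omega_T}$.*

*Proof.* By (3.4), $\beta^*\le CTH+\log2$. So $\beta^*$ is bounded, and $\beta^*\lesssim TH$ wherever $TH\gtrsim1$. This covers the part of $\partial\Omega_T$ lying on $\partial\Omega$, because there $C_0\varepsilon\ge T^{-1/2}$. Put $a=(R-1)T^{-1/2}$. Together with Lemma 4.2, we obtain
$$\beta^*(\lambda)\le C_2TH(\lambda)+\tfrac12\beta^*(\lambda+ia)\quad\text{on }\partial\Omega_T.\tag{4.7}$$
We claim that, on $\overline{\Omega_T}$,
$$\beta^*(\lambda)\le C_2T\sum_{j=0}^{l-1}2^{-j}H(\lambda+ija)+2^{-l}\sup\beta^*.$$
This is trivial for $l=0$. If it holds for $l$, then (4.7) gives it for $l+1$ on the boundary. The maximum principle, applied to $\beta(x,t,\cdot)$ for each $x$, gives it inside. Now let $l\to\infty$ and use $H(\lambda+ija)\le(1+jR)H(\lambda)$. ∎

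**Proof of Theorem 1.** For smooth solutions, Proposition 4.3 and (3.3) give $\|q(t)\|_\infty\lesssim T$.

Choose $\kappa=C_3T$ larger than both $2\|q(t)\|_\infty$ and $C_0\sup\varepsilon$, and let $\lambda=-k/2+i\kappa$. Then (2.2) with $f=q(t)$ has solutions with $|m|,|n|\le1/2$, and these represent $\psi^\mp$. By (2.3), (3.4) and Proposition 4.3,
$$\|P_\lambda q(t)\|_\infty\lesssim\beta^*(\lambda)+\sup_{|I|=1/\kappa}\kappa\int_I(\rho^-+\rho^+)\,dx\lesssim TH(\lambda).$$
The reciprocal of the symbol of $P_\lambda$ has $C^2$ norm $O(\kappa)$ on $[k-\frac32,k+\frac32]$. Hence
$$\|\square_kq(t)\|_\infty\lesssim T^2H(-k/2+i\kappa).$$
Summing with (3.1) gives $\|q(t)\|_M\lesssim T^2$.

So smooth solutions are global, with bounds depending only on $A$. Density and the local theory extend the solutions, the bounds and Lipschitz dependence to all data in $M$. Negative times follow from the symmetry $q\mapsto\bar q(x,-t)$.

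Finally, $A^{-1}q(x/A,t/A^2)$ is a solution whose initial $M$ norm is bounded by an absolute constant. The amplitude bound for this solution is (1.2). ∎

## 5. Proof of Theorem 2(a)

Let $T_j\to\infty$ and $x_j\in\mathbb R$ be arbitrary. It suffices to prove $\limsup|q(x_j,T_j)|/T_j\le16/(3\pi)$ along a subsequence.

Convolving $q_0$ with nonnegative mollifiers, choose smooth solutions $q^j$ with $q^j(0)\to q_0$ in $M$ and $|q^j(x_j,T_j)-q(x_j,T_j)|\le1$. Sections 3 and 4 apply to every $q^j$ with $t_0=T=T_j$ and the same sequence $c_k=\|\square_kq_0\|_\infty$.

**Step 1: continuation to the slit half-plane.** Let $O=\mathbb C_+\setminus(0,i]$. For $\lambda\in O$, the limits of $U(x,0,\lambda)$ at $\pm\infty$ have eigenvalues $\pm i\sqrt{\lambda^2+1}$, which are not purely imaginary.

We use standard facts on exponential dichotomies [Co, S]. Such a system has dichotomies on both half-lines, and the two lines of decaying solutions depend holomorphically on $\lambda$. When these lines are distinct, it has a dichotomy on $\mathbb R$. A dichotomy on $\mathbb R$ persists under uniformly small perturbations, with uniformly bounded projections that depend holomorphically on $\lambda$.

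Lemma 3.1 does not use smoothness, so the lines for $q_0$ are distinct on $\overline\Omega\cap O$. Hence they coincide only on a discrete subset $Z$ of the connected set $O$. On each compact subset of $O\setminus Z$ and for large $j$, the dichotomy projections $\Pi_j(\lambda)$ of $q^j(0)$ at $x_j$ are thus holomorphic and uniformly bounded. On $\overline\Omega\cap O$ they are the projections of Section 3.

**Step 2: subharmonic limits.** Let $\mathcal T_j(\lambda)$ be the transfer matrix of the Lax pair of $q^j$ from $(x_j,0)$ to $(x_j,T_j)$. It is entire and has determinant one. The functions
$$F_j=\frac{\log\|\mathcal T_j\|}{T_j},\qquad u_j^-=\frac{\log\|\mathcal T_j\Pi_j\|}{T_j},\qquad u_j^+=\frac{\log\|\mathcal T_j(1-\Pi_j)\|}{T_j}$$
are subharmonic.

By (3.4), some $x\in[x_j,x_j+T_j]$ satisfies $\int_0^{T_j}|q^j(x,t)|\,dt\lesssim T_j$. Compute $\mathcal T_j$ along the path through $(x,0)$ and $(x,T_j)$. The Hermitian parts of $U$ and $V$ give
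$$0\le F_j\lesssim\eta(1+|\xi|).\tag{5.1}$$
Locally uniformly on $O\setminus Z$, we have $|u_j^\pm|\le F_j+o(1)$ and $F_j=\max(u_j^-,u_j^+)+o(1)$.

By compactness of subharmonic functions [Hö, Theorem 4.1.9], a subsequence converges in $L^1_{\rm loc}$. The limits are subharmonic functions $F$ on $\mathbb C_+$ and $u^\pm$ on $O\setminus Z$, with $F=\max(u^-,u^+)$ on $O\setminus Z$.

**Step 3: comparison with a Green potential.** Put
$$\Lambda=\max(u^--4\xi\eta,\ u^++4\xi\eta).$$
Then
$$F-4|\xi|\eta\le\Lambda\le F+4|\xi|\eta.\tag{5.2}$$
So $\Lambda$ extends subharmonically across $Z$. Setting $\Lambda=F$ on $(0,i]$ makes it upper semicontinuous on $\mathbb C_+$. Define
$$h(\lambda)=\frac4\pi\int_0^1\nu\log\Big|\frac{\lambda+i\nu}{\lambda-i\nu}\Big|\,d\nu.$$
This function is nonnegative and continuous on $\overline{\mathbb C_+}$, and harmonic on $O$. It satisfies
$$\kappa h(i\kappa)\to\frac8{3\pi}\qquad(\kappa\to\infty).\tag{5.3}$$

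On the slit, $\Delta h$ has density $-8\nu$ and $\Delta(4|\xi|\eta)$ has density $8\nu$. So $h+4|\xi|\eta$ is harmonic across $(0,i)$. By (5.2), $\Lambda-h\ge F-h-4|\xi|\eta$. The right side is subharmonic near $(0,i)$, and the two sides agree on $(0,i)$. Hence $\Lambda-h$ satisfies the sub-mean inequality at these points. It is bounded near $i$, so it extends subharmonically to $\mathbb C_+$.

By (5.1) and (5.2), $\limsup\Lambda\le0$ on $\mathbb R$. Also $\Lambda\le C(1+|\xi|\varepsilon(\xi))=o(|\lambda|)$. This follows from (3.5) on $\Omega$, and from (5.1) and (5.2) outside $\Omega$. The maximum principle gives $\Lambda\le h$, and therefore
$$u^-+u^+\le2h.\tag{5.4}$$

**Step 4: recovering the amplitude.** Let $\beta_j(\lambda)$ be the function $\beta(x_j,T_j,\lambda)$ for $q^j$. By (3.2), on $\overline\Omega\cap O$,
$$\|\mathcal T_j\Pi_j\|\,\|\mathcal T_j(1-\Pi_j)\|=\|\Pi_j\|\cosh\beta_j\ge\tfrac12e^{\beta_j}.$$
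Fix a large $r$. The set $\overline\Omega\cap\{|\lambda|=r\}$ is compact in $O\setminus Z$. On it, (5.4) and Hartogs' lemma [Hö, Theorem 4.1.9] give $\beta_j/T_j\le2h+o(1)$ uniformly.

Let $H_r$ be the Poisson integral of $H(\xi)\mathbf 1_{|\xi|>r/2}$. Heights on $\partial\Omega_{T_j}$ are uniformly bounded, and $H$ has comparable values at nearby points. So $H\lesssim H_r$ on $\partial\Omega_{T_j}\cap\{|\lambda|\ge r\}$, uniformly in $j$ and in large $r$. Proposition 4.3 and the maximum principle now give
$$\beta_j/T_j\le2h+o(1)\operatorname{Im}(-1/\lambda)+CH_r\quad\text{on }\Omega_{T_j}\cap\{|\lambda|>r\},$$
where $o(1)$ is independent of $\lambda$.

Set $\lambda=i\kappa$, multiply by $\kappa$, and let $\kappa\to\infty$ and then $j\to\infty$. By (3.3) and (5.3),
$$\limsup_j\frac{|q^j(x_j,T_j)|}{T_j}\le\frac{16}{3\pi}+C\int_{|\xi|>r/2}H(\xi)\,d\xi.$$
Let $r\to\infty$. ∎

## 6. Proof of Theorem 2(b)

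The main step is the following proposition.

**Proposition 6.1.** *Let $c_*<16/(3\pi)$. There are $T_N\to\infty$ and functions $w_N$, tending to zero in every $H^s$, such that the solution with data $1+w_N$ satisfies $|q(0,T_N)|>c_*T_N$.*

We first construct a multi-breather that starts exponentially close to the Stokes wave in $L^\infty$. We then localize it by smearing its spectral data. We need one continuity statement.

**Lemma 6.2.** *If a sequence of data is bounded in $C_b^4$ and converges locally uniformly, the solutions converge locally uniformly to the solution with the limiting data.*

*Proof.* The data are bounded in $M^2$. By Theorem 1 and persistence of regularity, on bounded time intervals the solutions are bounded in $M^2$ and uniformly Lipschitz in time with values in $M$. By Arzelà–Ascoli they are precompact for locally uniform convergence. Any limit solves (1.1) in distributions. By Fatou's lemma it is Lipschitz in time with values in $M$. Uniqueness identifies it. ∎

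### 6.1. A formula for multi-breathers

We use the classical Darboux transformation [MS]. Let $\psi\ne0$ solve the Lax pair at $\lambda_1\in\mathbb C_+$, and let $P$ be the orthogonal projection onto $\psi$. Then $q+4(\operatorname{Im}\lambda_1)P_{12}$ solves (1.1). Multiplication by $\lambda-\bar\lambda_1-(\lambda_1-\bar\lambda_1)P$ maps Lax solutions for $q$ to Lax solutions for the new potential.

Iterating with distinct $\lambda_1,\dots,\lambda_n$ and solutions $\psi_j$ gives a matrix polynomial $\mathcal D=\lambda^n+\mathcal D_1\lambda^{n-1}+\cdots$ with
$$\mathcal D(\lambda_j)\psi_j=0,\qquad\mathcal D(\bar\lambda_j)\psi_j^\perp=0.\tag{6.1}$$
The new solution is $q+2i(\mathcal D_1)_{12}$. The coefficients of $\mathcal D$ are smooth functions of the lines $\mathbb C\psi_j$.

Fix a compact interval $J\subset(0,\pi/2)$. Fix an open ellipse $\mathcal O$ with foci at the ends of $J$ and closure in $\{0<\operatorname{Re}\theta<\pi/2\}$. For a complex measure $\sigma$ on $J$, let $\|\sigma\|_*$ be its norm as a functional on the space $H^\infty(\mathcal O)$ of bounded holomorphic functions. For $y=(y_1,y_2)\in H^\infty(\mathcal O)^2$ put
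$$F_{\sigma,y}(z)=\int\frac{z\,y_1(\theta)}{z-e^{i\theta}}\,d\sigma(\theta)+\int\frac{z\,e^{2i\theta}y_2(\theta)}{z+e^{i\theta}}\,d\bar\sigma(\theta),$$
$$(K_\sigma y)(\theta)=\big(F_{\sigma,y}(-e^{-i\theta}),\ F_{\sigma,y}(e^{-i\theta})\big).$$
The kernels are bounded and holomorphic on $\mathcal O\times\mathcal O$. Hence $K_\sigma$ and the functional $y\mapsto F_{\sigma,y}(\infty)$ have norm $O(\|\sigma\|_*)$. Both are real-linear in $\sigma$. When $1-K_\sigma$ is invertible, define
$$\mathcal Q(\sigma)=1+F_{\sigma,y}(\infty),\qquad y=(1-K_\sigma)^{-1}(1,1).$$
Finally, let $E_{x,t}(\theta)=\exp(-2ix\cos\theta+2t\sin2\theta)$.

**Lemma 6.3.** *Let $\mu=\sum_{j=1}^n\alpha_j\delta_{\theta_j}$ with distinct $\theta_j\in J$. There is a smooth global solution $q_\mu$ such that*
$$q_\mu(x,t)=e^{2it}\mathcal Q(E_{x,t}\mu)$$
*wherever the right side is defined. Put*
$$z_j=e^{i\theta_j},\qquad\gamma_j=\frac{\prod_l\sin(\theta_j+\theta_l)}{\prod_{l\ne j}\sin(\theta_j-\theta_l)}.$$
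*If $\alpha_jE_{x,t}(\theta_j)=\gamma_jz_j$ for all $j$, then $|q_\mu(x,t)|=1+2\sum_j\sin\theta_j$.*

*Proof.* Write $\lambda=(z-z^{-1})/2$, $k=(z+z^{-1})/2$ and $e(z)=(1,iz)^{\mathsf T}$. For the Stokes wave, $e^{it\sigma_3}e(z)e^{ik(x+2\lambda t)}$ solves the Lax pair. Both $z_j$ and $z_j^*=-\bar z_j$ lie over $\lambda_j=i\sin\theta_j$. Define $a_j$ by $\alpha_j=-i\gamma_ja_j$, and set
$$E_j=E_{x,t}(\theta_j),\qquad Y_j=e(z_j)+a_jE_je(z_j^*).$$
Then $e^{it\sigma_3}Y_j$ is proportional to a nonzero Lax solution at $\lambda_j$.

Apply the Darboux transformation with these solutions. Let $(\mathsf A,\mathsf B)$ be the first row of $e^{-it\sigma_3}\mathcal De^{it\sigma_3}$. Then $\mathsf A$ is monic of degree $n$ and $\deg\mathsf B<n$. The new solution is $e^{2it}(1+2i\mathsf B_{n-1})$, where $\mathsf B_{n-1}$ is the coefficient of $\lambda^{n-1}$. All its derivatives are bounded, because the lines $\mathbb CY_j$ follow autonomous smooth flows on the compact manifold $(\mathbb{CP}^1)^n$. Let $q_\mu$ be this solution multiplied by the unimodular constant $\prod z_j^2$.

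Put
$$f(z)=\mathsf A(\lambda)+iz\mathsf B(\lambda),\qquad\mathsf p(z)=(-2z)^{-n}\prod_l(1-z^2/z_l^2),\qquad F=f/\mathsf p.$$
Then $F(0)=1$ and $q_\mu=e^{2it}F(\infty)$. By partial fractions,
$$F(z)=1+\sum_j\Big(\frac{r_jz}{z-z_j}+\frac{s_jz}{z+z_j}\Big).$$
Here $f(z_j)=r_jz_j\mathsf p'(z_j)$ and $f(-z_j)=(-1)^ns_jz_j\mathsf p'(z_j)$. Since $\mathsf p(e^{i\theta})=\prod_li\bar z_l\sin(\theta-\theta_l)$, we have $\mathsf p(z_j^*)=i\gamma_jz_j\mathsf p'(z_j)$. Also $e(z)^\perp=i\bar z\,e(-z)$ for $|z|=1$. These formulas give
$$\begin{aligned}(\mathsf A,\mathsf B)(\lambda_j)\,Y_j&=z_j\mathsf p'(z_j)\big[r_j-\alpha_jE_jF(z_j^*)\big],\\(\mathsf A,\mathsf B)(\bar\lambda_j)\,Y_j^\perp&=i(-1)^n\mathsf p'(z_j)\big[s_j-z_j^2\,\overline{\alpha_jE_j}\,F(-z_j^*)\big].\end{aligned}\tag{6.2}$$
By (6.1), both brackets vanish. So, with $\sigma=E_{x,t}\mu$ and $y(\theta)=(F(-e^{-i\theta}),F(e^{-i\theta}))$, we have $F=1+F_{\sigma,y}$. Thus $y=(1,1)+K_\sigma y$, which proves the formula.

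If $\alpha_jE_j=\gamma_jz_j$, then $a_jE_j=iz_j$ and $Y_j=(1+iz_j)(1,1)^{\mathsf T}$. After conjugation by $e^{it\sigma_3}$, each Darboux step then uses the projection onto $(1,1)$. It therefore adds $2\sin\theta_j$ to the amplitude. ∎

### 6.2. Proof of Proposition 6.1

Fix a small $\epsilon>0$ and let $J=\{\theta\in(0,\pi/2):\epsilon\le\sin^2\theta\le1-\epsilon\}$. Constants now depend on $\epsilon$. For large $N$, take the nodes, time and measure given by
$$\sin^2\theta_j=\frac jN\quad\big(\epsilon N\le j\le(1-\epsilon)N\big),\qquad T=\Big(\frac\pi4+\epsilon\Big)N,\qquad\mu_0=\sum_j\gamma_jz_je^{-2T\sin2\theta_j}\delta_{\theta_j}.$$
Let $n$ be the number of nodes. By Lemma 6.3,
$$\frac{|q_{\mu_0}(0,T)|}T\longrightarrow\frac{2\int_\epsilon^{1-\epsilon}\sqrt a\,da}{\pi/4+\epsilon}\qquad(N\to\infty).\tag{6.3}$$
The right side tends to $16/(3\pi)$ as $\epsilon\to0$. Fix $\epsilon$ so that it exceeds $c_*$.

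**Step 1: $\mu_0$ is exponentially small.** On $(0,\pi/2)^2$, consider the kernel
$$\mathcal K(\theta,\theta')=\log\Big|\frac{\sin(\theta+\theta')}{\sin(\theta-\theta')}\Big|=\log\Big|\frac{\tan\theta+\tan\theta'}{\tan\theta-\tan\theta'}\Big|=\sum_{l\ge1}\frac2l\sin2l\theta\,\sin2l\theta'.$$
It is nonnegative, and decreases as $\theta'$ moves away from $\theta$ on either side. Comparing a sum with an integral in the variable $\sin^2\theta'$ gives
$$\log|\gamma_j|\le\sum_{l\ne j}\mathcal K(\theta_j,\theta_l)\le N\int_0^{\pi/2}\mathcal K(\theta_j,\theta')\sin2\theta'\,d\theta'=\frac{\pi N}2\sin2\theta_j.$$
So the weights of $\mu_0$ have modulus at most $e^{-2\epsilon N\sin2\theta_j}$. Its total variation is therefore $O(e^{-cN})$.

**Step 2: invertibility at the peak.** Let $\sigma_0=E_{0,T}\mu_0=\sum\gamma_jz_j\delta_{\theta_j}$. We claim that
$$\|(1-K_{\sigma_0})^{-1}\|\le N^{CN}.\tag{6.4}$$
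Since $K_{\sigma_0}$ has finite rank, it suffices to bound $y$ when $(1-K_{\sigma_0})y=g$.

Put $F=F_{\sigma_0,y}$, and denote its partial fraction coefficients again by $r_j,s_j$. Since $F(0)=0$, the function $f=\mathsf pF$ lies in the span of $z^{-n+1},\dots,z^n$. Counting dimensions shows that $f=\mathsf A(\lambda)+iz\mathsf B(\lambda)$ with $\deg\mathsf A,\deg\mathsf B<n$.

The algebraic identities (6.2) hold for this $F$, with $Y_j=(1+iz_j)(1,1)^{\mathsf T}$. The brackets now equal $\gamma_jz_jg_1(\theta_j)$ and $\gamma_jz_jg_2(\theta_j)$. We have $|\gamma_j\mathsf p'(z_j)|=|\mathsf p(z_j^*)|\le1$ and $|1+iz_j|\gtrsim1$. Hence
$$|(\mathsf A+\mathsf B)(\lambda_j)|+|(\mathsf B-\mathsf A)(\bar\lambda_j)|\lesssim\|g\|.$$
The $\lambda_j$ are separated by at least $1/(2N)$. Lagrange interpolation gives $|f|\le N^{CN}\|g\|$ on the unit circle. Since $|\mathsf p'(z_j)|\ge(\pi N)^{-N}$, the same type of bound holds for $r_j$ and $s_j$. It then holds for $y=g+K_{\sigma_0}y$, which proves (6.4).

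**Step 3: localization.** Let $\mu$ be the measure on $J$ whose density is a polynomial of degree at most $N^2$, and whose moments up to order $N^2$ equal those of $\mu_0$. The orthonormal Legendre polynomials on $J$ have polynomially growing $C^1$ norms. So by Step 1, the density of $\mu$ has $C^1$ norm $O(N^Ce^{-cN})$. Define $w_N$ by
$$1+w_N(x)=\mathcal Q(E_{x,0}\mu).$$
The phase $\cos\theta$ has no critical point on $J$. One integration by parts, with Cauchy's estimate for the test function, gives for every $l\ge0$
$$\|\partial_x^l(E_{x,0}\mu)\|_*\lesssim_l\langle x\rangle^{-1}N^Ce^{-cN}.$$
By the Neumann series, $w_N$ is well defined and $\partial_x^lw_N$ obeys the same bound. Thus $w_N\to0$ in every $H^s$.

By Bernstein's approximation theorem, a function of norm one in $H^\infty(\mathcal O)$ is within $O(e^{-cN^2})$ on $J$ of a polynomial of degree $N^2$. Hence $\|\mu-\mu_0\|_*\lesssim e^{-cN^2}$, and
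$$\|E_{0,T}\mu-\sigma_0\|_*\lesssim e^{CN-cN^2},\qquad\|\sigma_0\|_*\le e^{CN}.$$
By (6.4), $\mathcal Q(E_{0,T}\mu)$ is defined for large $N$, and
$$\big|\mathcal Q(E_{0,T}\mu)-\mathcal Q(\sigma_0)\big|\le1.\tag{6.5}$$

**Step 4: identification of the solution.** Fix a large $N$ and approximate $\mu$ by Riemann sums $\mu_l$. They converge to $\mu$ in $\|\cdot\|_*$ and have uniformly small total variation. So the data $q_{\mu_l}(x,0)=\mathcal Q(E_{x,0}\mu_l)$ are bounded in $C_b^4$ and converge locally uniformly to $1+w_N$. Also $q_{\mu_l}(0,T)\to e^{2iT}\mathcal Q(E_{0,T}\mu)$.

By Lemma 6.2, the solution with data $1+w_N$ takes this value at $(0,T)$. Since $|\mathcal Q(\sigma_0)|=|q_{\mu_0}(0,T)|$, the proposition follows from (6.3) and (6.5). ∎

### 6.3. Genericity

Let $q_w$ be the solution with data $1+w$. For $l\ge1$ put
$$\mathcal U_l=\Big\{w\in H^s:\ \|q_w(t)\|_\infty>\Big(\frac{16}{3\pi}-\frac1l\Big)t\ \text{ for some }t>l\Big\}.$$
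This set is open, by Theorem 1 and the embedding $H^s\subset M$.

To see that it is dense, let $w_0\in C_c^\infty$. Proposition 6.1 gives $w_N$, arbitrarily small in $H^s$, whose solution satisfies the required inequality at a point $(0,T_N)$ with $T_N>l$. As $X\to\infty$, the data $1+w_0(\cdot+X)+w_N$ stay bounded in $C_b^4$ and converge locally uniformly to $1+w_N$. By Lemma 6.2 and translation invariance, $w_0+w_N(\cdot-X)\in\mathcal U_l$ for large $X$.

By Baire's theorem, $\bigcap_l\mathcal U_l$ is a dense $G_\delta$ set. It consists exactly of those $w$ for which $\limsup\|q_w(t)\|_\infty/t\ge16/(3\pi)$. By part (a), this is the set where equality holds. ∎
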